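\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}
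\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Hecke orbits, quadratic periods and series for $1/\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We run Baker's method along Hecke orbits and obtain a lower bound, polynomial in the height of the coefficients, for linear forms in $\pi,\omega^2,\omega\eta,\eta^2$, where $\omega,\eta$ are a period and its quasi-period. The same bound holds for the periods of a K3 surface along a cycle. Consequently a Ramanujan-type formula for $1/\pi$ either is exact and comes from complex multiplication, or fails by at least a fixed negative power of the height of its coefficients.
\end{abstract}

\maketitle

Ramanujan \cite{Ram} found series such as
$$\sum_{n\geq 0}\frac{(\frac12)_n^3}{n!^3}\,\frac{42n+5}{64^n}=\frac{16}{\pi},\qquad
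\sum_{n\geq 0}\frac{(\frac12)_n(\frac14)_n(\frac34)_n}{n!^3}\,\frac{26390n+1103}{99^{4n}}=\frac{9801}{2\sqrt2\,\pi}.$$
Hypergeometric evaluations are now often guessed from numerical agreement and proved afterwards. Au \cite{Au} proves many in which no power of $\pi$ occurs in the denominator, and points to the others as less well understood. For series like the two above we ask the opposite question: how close can a formula come to being true without being true?

Both examples have the shape
\begin{equation}\label{shape}
\sum_{n\geq 0}\frac{(\frac12)_n(s)_n(1-s)_n}{n!^3}\,(a_0+a_1n+a_2n^2)\,z^n=\frac{\alpha}{\pi},
\end{equation}
where $0<s<1$ is rational and $z,a_0,a_1,a_2,\alpha$ are algebraic. We assume $z\notin\{0\}\cup[1,\infty)$ and use analytic continuation when $|z|\geq1$. Polynomials of higher degree reduce to this case by the hypergeometric differential equation. We call $z$ \emph{singular} if the abelian variety attached to $(s,z)$ in Section \ref{sec:ex} has complex multiplication (CM). For $s=\frac12,\frac13,\frac14,\frac16$ these are the classical singular values.

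Let $h$ be the absolute logarithmic Weil height. We say that complex numbers $\theta_1,\dots,\theta_m$ have \emph{property} (L) if for every $d$ there is a constant $C$ such that
$$\sum_i\beta_i\theta_i=0\qquad\text{or}\qquad\Big|\sum_i\beta_i\theta_i\Big|\geq e^{-C(1+h(\beta))}$$
for all $\beta\in\Qb^m$ with $[\Q(\beta):\Q]\leq d$. This is the inequality that Liouville's argument gives for algebraic $\theta_i$. Its dependence on $h(\beta)$ is best possible, apart from the value of $C$.

\begin{mainthm}\label{thmA}
Fix $s$ and $z$.
\begin{enumerate}
\item For every $d$ there is $C=C(s,z,d)$ with the following property. If $\beta=(a_0,a_1,a_2,\alpha)$ generates a field of degree at most $d$, and the two sides of \eqref{shape} differ by less than $e^{-C(1+h(\beta))}$, then they are equal.
\item If $z$ is not singular, then \eqref{shape} holds only for $\beta=0$. If $z$ is singular, then it holds exactly for the multiples of one vector $\beta$, which has $a_2=0$ and $\alpha\neq0$.
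\end{enumerate}
\end{mainthm}

This is deduced from an estimate for periods.

\begin{mainthm}\label{thmB}
Let $F\subset\R$ be a totally real field acting, up to isogeny, on an abelian variety $A/\Qb$ of dimension $[F:\Q]$. For example, $A$ may be any elliptic curve over $\Qb$. Take a basis of the plane in $H^1_{\dR}(A/\Qb)$ on which $F$ acts through its given embedding, and let $\omega,\eta$ be the integrals of this basis over a nonzero class in $H_1(A,\Q)$. Then
$$\pi,\quad \omega^2,\quad \omega\eta,\quad \eta^2$$
have property \textup{(L)}. They are linearly independent over $\Qb$ unless $A$ has CM, in which case the relations form a line.
\end{mainthm}

\begin{mainthm}\label{thmC}
Let $X/\Qb$ be a K3 surface, $\gamma\in H_2(X,\Q)$, and $\xi_1,\dots,\xi_{22}$ a basis of $H^2_{\dR}(X/\Qb)$. Then $\pi,\int_\gamma\xi_1,\dots,\int_\gamma\xi_{22}$ have property \textup{(L)}.
\end{mainthm}

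In particular no number $\pi^{-1}\int_\gamma\xi$ is a Liouville number, or a $U$-number in Mahler's classification.

The earlier work falls into four groups.
\begin{itemize}
\item Modular forms produce an identity at each classical singular value. Cohen and Guillera \cite{CG} list the $36$ rational series obtained in this way, and leave open whether others exist. See also \cite{CGG}.
\item Baker's method \cite{Baker}, in the sharp form that goes back to Feldman, gives bounds of type (L) for linear forms in periods of $1$-forms; see Gaudron \cite{Gaudron}. The sums \eqref{shape} are quadratic in such periods. For quartic surfaces, Lairez and Sert\"oz \cite{LS} prove a different kind of bound, in which the cycle varies and the form is fixed.
\item G.~Chudnovsky \cite{Chud} proved that $\omega/\pi$ and $\eta/\pi$ are algebraically independent for an elliptic curve. Quantitative versions of this (see \cite{Bru}) essentially cover Theorem \ref{thmB} for elliptic curves with CM, but not for those without.
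\item Grothendieck's period conjecture predicts which of our linear forms vanish. Gao, Ullmo and Yafaev \cite{GUY} proposed a conjectural analytic subspace theorem on Shimura varieties as a route to quadratic relations. A preprint of December 2026 \cite[Theorem 7.3]{OAI} announces a general theorem on algebraic relations among periods. We know it only through later preprints that use it, such as \cite{Ising,Joint}. Judging from these, it implies our non-vanishing statements, so we claim no priority for those or for Corollaries \ref{cor36} and \ref{corfin}. We do not use it.
\end{itemize}
What is new here is the inequality (L), which no non-vanishing statement provides. We know of no earlier lower bound for the linear forms of Theorem \ref{thmB} in the case without CM.

The idea is as follows. After adjoining some Hodge classes, a very small linear form gives an algebraic de Rham vector which is almost fixed by a large rational spin group $B$. We construct an auxiliary function with zeros at Hecke translates of $A$. Galois conjugation moves these zeros. By a spectral gap and a Schwarz lemma, $B$ moves most of them too. Together the two actions generate all the Hecke translations, and the function acquires too many zeros.

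Several things are not achieved. We have not computed $C$, nor its dependence on $d$ and $z$. The method also does not reach the series for $1/\pi^c$ with $c\geq2$ in \cite{CG}.

\section{Preliminaries}

\subsection{Heights}
We view $\Qb$ inside $\CC$. The height of a tuple $(x_1,\dots,x_m)$ is that of the point $(1:x_1:\dots:x_m)$. On a quasi-projective variety we use the height from any fixed projective embedding. For a morphism $\phi$ one has $h(\phi(x))\ll1+h(x)$, and if $\phi$ is finite also $h(x)\ll1+h(\phi(x))$. Property (L) depends only on the $\Qb$-span of the $\theta_i$. It passes to subspaces and is unchanged by a common nonzero factor.

If $K$ is a number field and $x\in\Qb^\times$, then $h(x)=h(1/x)$ gives
\begin{equation}\label{liouville}
\int_{\Gal(\Qb/K)}\log^+\frac1{|\sigma x|}\,d\sigma\leq[K:\Q]\,h(x).
\end{equation}

\subsection{Clifford data}
Let $A/\Qb$ be a polarized abelian variety, and let $F\subset\R$ be a totally real field acting on $A$, up to isogeny, by self-adjoint endomorphisms. Write $H_1=H_1(A,\Q)$, and identify $H_1\otimes\CC$ with $H_1^{\dR}(A/\Qb)\otimes\CC$.

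\begin{definition}
An $F$-subspace $V\subset\End_F(H_1)$ of dimension $w\geq2$ is a \emph{Clifford datum} if the following hold.
\begin{enumerate}
\item[(C1)] Every $v\in V$ is skew-adjoint and $v^2=q(v)\in F$. At each real place of $F$ the form $q$ has signature $(2,w-2)$, and the complex structure on the corresponding summand of $H_1\otimes\R$ is $v_1v_2$, for orthogonal real vectors with $q(v_1)=q(v_2)=1$.
\item[(C2)] $V\otimes_\Q\CC$ is spanned by endomorphisms of $H_1^{\dR}(A/\Qb)$.
\item[(C3)] Let $\lambda$ be a finite place of $F$. For a large enough number field $K$ there is a continuous homomorphism $\sigma\mapsto g_\sigma$ from $\Gal(\Qb/K)$ to $\Spin(V)(F_\lambda)$ such that $\sigma$ acts on $H_1\otimes_FF_\lambda$ as a unit scalar times $g_\sigma$. If $0\neq\gamma\in V$ and $\sigma$ runs through any open subgroup, the vectors $g_\sigma\cdot\gamma-\gamma$ span $V\otimes_FF_\lambda$.
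\end{enumerate}
\end{definition}

Here $g\cdot v=gvg^{-1}$. We put $(v,v')=\frac12(vv'+v'v)$. The space $V_\CC=V\otimes_F\CC$ is a summand of $V\otimes_\Q\CC$, and by (C2) it has a $\Qb$-structure $V^{\dR}$. Heights and degrees of vectors in $V^{\dR}$ refer to a fixed basis. All three theorems above come from the next one, which is proved in Section \ref{sec:proof}.

\begin{theorem}\label{main}
Let $V$ be a Clifford datum, $0\neq\gamma\in V$ and $d\geq1$. There is a constant $C$ such that
$$|(\xi,\gamma)-\xi_0|\geq e^{-C(1+h(\xi,\xi_0))}$$
whenever $0\neq\xi\in V^{\dR}$ and $\xi_0\in\Qb$ are defined over a field of degree at most $d$.
\end{theorem}

\subsection{A Schwarz lemma}
\begin{lemma}\label{schwarz}
Let $\cN$ be a connected complex manifold of dimension $m$ with a Riemannian metric, and $\mathcal M\subset\cN$ a real analytic, totally real submanifold of dimension $m$. Fix nonempty compact sets $\cN_0\subset\cN$ and $\mathcal M_0\subset\mathcal M$. There is $c>0$ such that the following holds for all $0<\rho<c$, $0<\eps\leq1$ and $\tau>0$. Put $\rho_*=\exp(-\rho^{-2m-2})$. Let $\varphi$ be holomorphic on $\cN$ with $|\varphi|\leq1$, and let $S\subset\mathcal M_0$. Suppose that
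\begin{itemize}
\item the $\rho$-neighbourhood of $S$ in $\mathcal M$ has volume at least $\eps$;
\item $|\varphi|\leq\rho_*^{\,\tau}$ on the ball of radius $\rho_*$ in $\cN$ about each point of $S$.
\end{itemize}
Then $\log|\varphi|\leq-c\tau\eps/\rho$ on $\cN_0$.
\end{lemma}
\begin{proof}
See Appendix \ref{appS}.
\end{proof}

\subsection{Matrix coefficients}
Let $G$ be a simply connected, absolutely almost simple group over $\Q_\ell$ of rank at least $2$. Let $\cK$ be a compact open subgroup and $\|\cdot\|$ the matrix norm in a faithful representation. By Oh \cite{Oh} there are $C,\theta>0$ such that
\begin{equation}\label{decay}
|\langle gv,v'\rangle|\leq C\|g\|^{-\theta}\|v\|\,\|v'\|\qquad(g\in G(\Q_\ell))
\end{equation}
for all $\cK$-fixed vectors $v,v'$ in any unitary representation without nonzero $G(\Q_\ell)$-fixed vectors. For strong approximation and the Borel density theorem we refer to \cite{PR}.

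\section{Hecke orbits}

From now on $V,\gamma,d$ are fixed. The letters $C,c$ denote positive constants which depend only on these and on the choices made in this section.

\subsection{Two spin groups}
Let $n=w+8$. Let $M$ be the Clifford algebra over $\Q$ with anticommuting generators $e_0,\dots,e_n$, where $e_0^2=1$ and $e_i^2=-1$ for $i\geq1$. Declare the monomials orthonormal. Then left multiplication by $e_0$ is symmetric, and left multiplication by any other $e_i$ is skew. The space $H=H_1\otimes_\Q M$ is the homology of a power of $A$, with the product polarization.

Identify $v\in V$ with $v\otimes e_0$, and $e_i$ with $1\otimes e_i$ for $i\geq1$. Put
$$L=V\oplus Fe_1\oplus\dots\oplus Fe_n\subset\End_F(H).$$
Every element of $L$ is skew-adjoint with square in $F$, and the sum is orthogonal. The Clifford algebra of $L$ is simple, so $G=\Spin(L)$ embeds in $\Sp(H)$. Its subgroup $\Spin(V)$ acts by $g\otimes1$.

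Fix an integer $m_0>0$ such that $\gamma'=\gamma+m_0e_1$ has totally negative square, and put
$$L'=F\gamma'\oplus Fe_2\oplus\dots\oplus Fe_n,\qquad B=\Spin(L').$$
We write $G_\infty=G(F\otimes_\Q\R)$, $G_\CC=G(F\otimes_\Q\CC)$ and $G_\lambda=G(F_\lambda)$, and likewise for $B$. The group $B_\infty$ is compact and connected, while $G_\infty$ has no compact factor. Let $r=\dim G_\CC$.

Choose a self-dual lattice $\Lambda\subset H$. Choose a prime $\ell>3$ which splits completely in $F$ and for which $\Lambda\otimes\Z_\ell$ is stable under $\mathcal O_F$, and a place $\lambda\mid\ell$. For $y\in G_\lambda$, let $y\Lambda$ be the self-dual lattice obtained by applying $y$ to the $\lambda$-component of $\Lambda$. Let $\Gamma\subset G(F)$ consist of the elements that preserve $\Lambda$ away from $\lambda$ and are trivial modulo $3$, and let $\Gamma_B=\Gamma\cap B(F)$. These are lattices in $G_\infty\times G_\lambda$ and $B_\infty\times B_\lambda$. By strong approximation $\Gamma$ is dense in $G_\infty$ and in $G_\lambda$, and $\Gamma_B$ is dense in $B_\infty$.

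Since $\dim L=2w+8$, the space $L\otimes F_\lambda$ contains a dual pair $I,I^*$ of totally isotropic subspaces of dimension $w+2$. Take the cocharacter of $G_\lambda$ with weight $-2$ on $I$, weight $2$ on $I^*$ and weight $0$ on their orthogonal complement. Let $a$ be its value at $\ell$. Choose a compact open subgroup $\cK\subset G_\lambda$ which fixes $\Lambda$ and has an Iwahori factorization for this cocharacter. Then $\cK a\cK a^j\cK=\cK a^{j+1}\cK$.

For a right $\cK$-invariant set $S\subset G_\lambda$, let $\mu_j(g,S)$ be the proportion of $\kappa\in\cK$ with $g\kappa a^j\in S$. It depends only on the coset $g\cK$, and the last identity gives
\begin{equation}\label{step}
\mu_{j+1}(1,S)=\int_\cK\mu_j(\kappa a,S)\,d\kappa .
\end{equation}

\subsection{Algebraic points}
The lattice $\Lambda$ defines a principally polarized abelian variety $A_0$, isogenous to a power of $A$. A \emph{frame} is a symplectic basis of $H_1^{\dR}$ whose first half spans the Hodge filtration $\Fil$. Fix a frame $\mathcal E$ of $A_0$ over $\Qb$ and a level $3$ structure. Matrices will be written in the basis $\mathcal E$.

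Let $K$ be a number field over which all of this is defined and for which (C3) holds. By (C2) we may assume that $L_\CC=L\otimes_F\CC$ and $\mathfrak g=\operatorname{Lie}G_\CC$ are spanned by matrices over $K$. We enlarge $K$ once more in the next proof.

\begin{proposition}\label{points}
There are a smooth, geometrically irreducible, quasi-projective variety $Z/K$ of dimension $r$, a connected open set $\mathcal U=G_\infty\mathcal U\subset G_\CC$ containing $1$, and local biholomorphisms $\Phi_y:\mathcal U\to Z(\CC)$ for $y\in G_\lambda$, with the following properties.
\begin{enumerate}
\item $\Phi_y$ depends only on $y\Lambda$, and $\Phi_{\beta y}(\beta u)=\Phi_y(u)$ for $\beta\in\Gamma$.
\item Each $X\in\mathfrak g$ defined over $K$, viewed as a left-invariant vector field, corresponds under every $\Phi_y$ to one algebraic vector field on $Z$ defined over $K$.
\item The points $x_y=\Phi_y(1)$ are algebraic, and $\sigma x_y=x_{g_\sigma y}$ for $\sigma\in\Gal(\Qb/K)$.
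\item There are algebraically independent regular functions $f_1,\dots,f_r$ on $Z$ over $K$, and a neighbourhood $\cN_1$ of $1$ in $G_\CC$, such that the $f_i\circ\Phi_y$ are bounded on $G_\infty\cN_1$ uniformly in $y$.
\item For fixed $g\in G_\lambda$, we have $h(x_y)\ll j^2$ for all $j\geq1$ and $y\in g\cK a^j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal A$ be the moduli space of principally polarized abelian varieties with level $3$ structure, and $\mathcal P\to\mathcal A$ the bundle of frames. For $u\in\Sp(H\otimes\CC)$ with $u\Fil$ in the Siegel space, put
$$\Phi_y(u)=\big(y\Lambda\backslash (H\otimes\CC)/u\Fil,\ u\mathcal E\big)\in\mathcal P(\CC),$$
with the level structure inherited from $\Lambda$. This is a local biholomorphism, and it satisfies (1). The matrix of the Gauss--Manin connection in the tautological frame is an algebraic $1$-form on $\mathcal P$ over $K$, whose pull-back is $u^{-1}du$. Hence the dual vector fields are algebraic, which gives (2). This description of $\mathcal P$ is that of Fonseca \cite{Fon}, following Movasati. The point $x_y$ is obtained from $A_0$ by the $\ell$-power quasi-isogeny attached to $y\Lambda$. So (3) follows from (C3).

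Now restrict to $\mathcal U=\{u\in G_\CC:u\Fil\in G_\infty\Fil\}$, and let $Z$ be the Zariski closure of $\Phi_1(\mathcal U)$. It contains every $\Phi_y(\mathcal U)$, because $G_\lambda=\Gamma\cK$. By (C1), $G_\infty\Fil$ is a Hermitian symmetric subdomain of the Siegel space. Its quotient by $\Gamma\cap\cK$ is an algebraic variety mapping algebraically to $\mathcal A$, by Baily--Borel and Borel \cite{Borel}. The group $G$ is the stabilizer of finitely many rational tensors of $H$. They define horizontal sections over this quotient, which are algebraic because the connection is regular. The frames in which these tensors have the same coordinates as in $\mathcal E$ form a variety of dimension $r$. Hence $\dim Z=r$.

Moreover $Z$ is the smallest closed subvariety through $x_1$ that is invariant under the vector fields of $\mathfrak g$, so it is defined over $K$. Its singular locus is invariant under these $r$ pointwise independent fields, so it is empty.

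(4) A Siegel cusp form over $\Qb$, evaluated on the frame, is a regular function $f$ on $\mathcal P$. Its Petersson norm is bounded. The Hodge norm of $u\mathcal E$ is independent of $y$ and invariant under left multiplication by $\Sp(H\otimes\R)$. So $f\circ\Phi_y$ is uniformly bounded on $\Sp(H\otimes\R)$ times a neighbourhood of $1$. By Cauchy's inequalities the same holds for $Yf$, where $Y$ is any fixed product of left-invariant vector fields.

The functions $Yf$ separate tangent vectors at $x_1$. Indeed, suppose $X\in\mathfrak{sp}(H\otimes\CC)$ kills all of them at $u=1$. Then all derivatives of the function $u\mapsto\frac d{dt}f(\Phi_1(e^{tX}u))|_{t=0}$ vanish at $1$, so it is zero. Quotients of cusp forms generate the function field of $\mathcal A$. Therefore $X$ acts trivially on the Siegel space, and $X=0$. We may thus choose $r$ of the $Yf$, defined over $\Qb$, which are local coordinates on $Z$ at $x_1$.

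(5) Let $y=g\kappa a^j$, and consider the lattices $g\kappa a^i\Lambda$ for $0\leq i\leq j$. Their abelian varieties have Faltings height at most $Cj$, by the isogeny estimate \cite{Fal}. So their moduli points have Weil height $O(j)$ \cite{Paz}. Two consecutive moduli points are the images of one point on a fixed Hecke correspondence. This correspondence is finite over $\mathcal A$, so that point has height $O(j)$ too.

Trivialize $\mathcal P$ over a finite open cover of $\mathcal A$. In these trivializations the action of the universal quasi-isogeny on $H_1^{\dR}$ is given by finitely many matrix-valued morphisms on open subsets of the correspondence. The frame of $x_y$ is therefore a fixed matrix times $j$ matrices of height $O(j)$.
\end{proof}

Near $x_y$ we regard the matrix $u$ as a function on $Z$, by inverting $\Phi_y$. The next estimate has no term $T\log T$, and this is what makes Theorem \ref{main} linear in the height. Expanding in algebraic coordinates for this purpose is an idea of Chudnovsky \cite{Chud}, used also in \cite{Gaudron}.

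\begin{lemma}\label{jets}
Fix a finite cover of $Z$ by affine open sets with \'etale coordinates $t_1,\dots,t_r$ over $K$, and let $x_y$ lie in one of them. Let $2\leq k\leq T$. Consider all products of at most $rT$ of the functions $f_i$ and at most $2k$ entries of $u^{\pm1}$. Their Taylor coefficients of order at most $T$ at $x_y$, in the coordinates $t$, lie in $K(x_y)$ and form a tuple of height at most $CT(1+h(x_y)+\log k)$.
\end{lemma}
\begin{proof}
See Appendix \ref{appJ}.
\end{proof}

The image of $\sigma\mapsto g_\sigma$ is a compact $\ell$-adic Lie group, so it has only finitely many open subgroups of index at most $d$. Let $\cG$ be their intersection. If $[K':K]\leq d$, the image of $\Gal(\Qb/K')$ contains $\cG$.

\begin{lemma}\label{generate}
$B_\lambda$ and $\cG$ generate a dense subgroup of $G_\lambda$.
\end{lemma}
\begin{proof}
The closure is an $\ell$-adic Lie group. Its Lie algebra contains $e_i\wedge e_{i'}$ and $(g\cdot\gamma')\wedge e_i$ for $i,i'\geq2$ and $g\in\cG$. By (C3) the vectors $g\cdot\gamma'$ span $(V\oplus Fe_1)\otimes F_\lambda$. Taking brackets, we obtain all of $\bigwedge^2(L\otimes F_\lambda)$. The closure is thus open and unbounded, so it is $G_\lambda$ by a theorem of Tits \cite{Prasad}.
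\end{proof}

\subsection{Distribution along orbits of $B$}
Fix a left-invariant metric on $G_\CC$, and give $B_\infty$ total volume $1$. For $j\geq1$ put
$$\eps=j^{-2},\qquad\rho=j^{-10}.$$
Let $S\subset G_\lambda$ be right $\cK$-invariant. Define $S^+$ to be the set of $y\in G_\lambda$ for which the $\rho$-neighbourhood in $B_\infty$ of
$$\{\beta^{-1}:\beta\in\Gamma_B,\ \beta y\in S\}$$
has volume at least $\eps$. It depends on $j$, and it is left $\Gamma_B$-invariant and right $\cK$-invariant. The second part of the next proposition is the usual equidistribution of Hecke points \cite{COU}.

\begin{proposition}\label{spread}
\begin{enumerate}
\item Fix $g\in G_\lambda$ and $b\in B_\lambda$. For all large $j$ and all $S$,
$$\mu_j(bg,S^+)\geq\mu_j(g,S)-3\eps.$$
\item Fix a small ball $\mathcal B$ about $1$ in $G_\infty$. There is $\eps_0>0$ such that, for all large $j$ and all $S$ with $\mu_j(1,S)\geq1-\eps_0$, at least half of $\mathcal B$ lies within distance $\rho$ of $\{\beta^{-1}:\beta\in\Gamma\cap S\}$.
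\end{enumerate}
\end{proposition}
\begin{proof}
(1) Put $\mathcal C=B_\lambda\cap g\cK g^{-1}$, and fix $y=g\kappa a^j$. Let $p$ be the proportion of $b'\in\mathcal C$ with $b'y\in S$, and $p'$ the proportion of $b'\in b\mathcal C$ with $b'y\in S^+$. It suffices to prove $p'\geq p-3\eps$ and then average over $\kappa$.

We first find a large subgroup of $B_\lambda$ fixing $y\cK$. Since $L'$ has codimension $w$, the isotropic space $g\kappa\cdot I$ meets $L'\otimes F_\lambda$ in dimension at least $2$. Choose $v_1,v_2$ in the intersection which are part of a basis of a fixed lattice. The elements $1+tv_1v_2$, $t\in\Q_\ell$, form a subgroup of $B_\lambda$, and their norm is $\asymp\max(1,|t|_\ell)$. With $v_i'=(g\kappa)^{-1}\cdot v_i\in I$ we have
$$y^{-1}(1+tv_1v_2)y=1+\ell^{4j}t\,v_1'v_2'.$$
The $v_i'$ are bounded. So for large $j$ the compact group $U=\{1+tv_1v_2:t\in\ell^{-j}\Z_\ell\}$ fixes $y\cK$.

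Give $\mathcal X=\Gamma_B\backslash(B_\infty\times B_\lambda)$ its invariant probability measure $|\cdot|$. The only $B_\lambda$-fixed vectors in $L^2(\mathcal X)$ are constants, because $\Gamma_B$ is dense in $B_\infty$. Let $O\subset B_\infty$ be the $\rho$-ball about $1$. Push the uniform probability measures on $O\times\mathcal C$ and $O\times b\mathcal C$ forward to $\mathcal X$, and call their densities $\chi$ and $\chi'$. These are $\mathcal C$-fixed and have $L^2$-norm at most $C\rho^{-C}$. If $\Pi$ denotes averaging over $U$, then \eqref{decay} gives
$$\|\Pi\chi-1\|^2=\int_U\langle v(\chi-1),\chi-1\rangle\,dv\leq C\ell^{-cj}\rho^{-C}\leq\eps^2$$
for large $j$, and likewise for $\chi'$. So the integral of $\chi$ or $\chi'$ over a $U$-invariant set differs from the measure of that set by at most $\eps$.

Let $\Sigma\subset\mathcal X$ be the image of $O\times\{b':b'y\in S\}$, and $\Sigma'$ the image of $B_\infty\times\{b':b'y\in S^+\}$. Both are $U$-invariant. By the definition of $S^+$, the set $\Sigma$ fills a proportion less than $\eps$ of each $B_\infty$-orbit outside $\Sigma'$. Hence $|\Sigma|\leq|\Sigma'|+\eps$, and
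$$p\leq\int_\Sigma\chi\leq|\Sigma|+\eps\leq|\Sigma'|+2\eps\leq\int_{\Sigma'}\chi'+3\eps=p'+3\eps .$$

(2) Now let $\mathcal X=\Gamma\backslash(G_\infty\times G_\lambda)$, and let $O$ be the $\rho$-ball in $G_\infty$. Let $\chi$ be the density coming from $O\times\cK$, and $\Sigma$ the image of $O\times S$. By \eqref{decay},
$$\mu_j(1,S)\leq\int_{\mathcal X}\chi(x)1_\Sigma(xa^j)\,dx\leq|\Sigma|+C\ell^{-cj}\rho^{-C}.$$
The set $\mathcal B\times\cK$ injects into $\mathcal X$. Let $\eps_0$ be a quarter of its measure. For large $j$, the set $\Sigma$ covers at least half of it. This is the assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Put $\Theta=(\xi,\gamma)-\xi_0$ and $\xi'=\xi+(\xi_0/m_0)e_1\in L_\CC$. The vector $\xi'$ is nonzero and is defined over an extension $K'/K$ of degree at most $d$. We have $(\xi',\gamma')=\Theta$ and $(\xi',e_i)=0$ for $i\geq2$. Since $B$ fixes the orthogonal complement of $L'$,
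\begin{equation}\label{almost}
\|\beta\cdot\xi'-\xi'\|\leq C|\Theta|\qquad(\beta\in B_\infty).
\end{equation}

We make two more fixed choices. By Lemma \ref{generate}, each of the finitely many cosets $\kappa a\cK$ contains a word in elements of $B_\lambda\cup\cG$. Fix such words, of length at most $R$. Only their letters and partial products will occur below as $b$ and $g$. Also fix a small ball $\mathcal B\subset G_\infty$ about $1$, and a connected complex neighbourhood $\cN_2$ of its closure, such that $\Phi_1(\cN_2)$ is relatively compact in an affine open subset of $Z$.

The parameters are chosen in the following order. First $j_0$ is large, and $k=\ell^{C_0j_0}$ for a constant $C_0$ found in Step 1. Next $j_1$ is large in terms of $k$. Then $C_1,C_2$ are large in terms of $k$ and $j_1$. None of these depends on $\xi$ or $\xi_0$, and the unnumbered constants $C,c$ do not depend on $j_0,j_1,C_1,C_2$. Put
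$$T=\lceil C_1(1+h(\xi,\xi_0))\rceil .$$
We assume $|\Theta|\leq e^{-C_2T}$ and derive a contradiction.

\subsection*{Step 1: the auxiliary function}
Let $\cV$ be the space of harmonic homogeneous polynomials of degree $k$ on $L_\CC$. It is an irreducible representation of $G_\CC$ of dimension $N\geq k$. It contains $(v,\cdot)^k$ for every isotropic $v$, so its elements do not all vanish at $\xi'$. Fix a basis $p_1,\dots,p_N$ over $K$.

For polynomials $P_1,\dots,P_N$ with integer coefficients and degree less than $T$ in each of $r$ variables, put
$$\mathbf p=\sum_{i=1}^NP_i(f_1,\dots,f_r)\,p_i:Z\to\cV,\qquad
\Psi(y,u)=\mathbf p(\Phi_y(u))\,(u^{-1}\cdot\xi').$$
Let $\ord(y)$ be the order of vanishing of $\Psi(y,\cdot)$ at $u=1$, and let $S_t=\{y:\ord(y)\geq t\}$.

Let $j\geq j_0$ and $y\in g\cK a^j$. The Taylor coefficients of $\Psi(y,\cdot)$ of order less than $T$, in the coordinates of Lemma \ref{jets}, are linear forms in the $NT^r$ coefficients of the $P_i$. By that lemma and Proposition \ref{points}(5), these linear forms have joint height at most
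\begin{equation}\label{ht}
CT(j^2+\log k)+O_k(1+h(\xi,\xi_0))\leq CTj^2 .
\end{equation}
For $y\in\cK a^{j_0}$ the lattice $y\Lambda$ lies between $\ell^{Cj_0}\Lambda$ and $\ell^{-Cj_0}\Lambda$. So there are at most $\ell^{Cj_0}$ such lattices, and their points $x_y$ are all defined over one extension of $K'$ of degree at most $\ell^{Cj_0}$.

Choose $C_0$ so large that $k$ exceeds twice the number of these lattices times the absolute degree of this field. Siegel's lemma \cite[\S2.9]{BG} then gives $P_i$, not all zero, with coefficients at most $e^{CTj_0^2}$ in absolute value, such that
\begin{equation}\label{start}
\mu_{j_0}(1,S_T)=1 .
\end{equation}
We have $\mathbf p\neq0$ because the $f_i$ are algebraically independent.

Using coordinates on $\mathfrak g$ defined over $K$, write
$$\Psi(y,u\exp X)=\sum_\nu\Psi_\nu(y,u)X^\nu .$$
By Proposition \ref{points}(2), $\Psi_\nu(y,1)$ is the value at $x_y$ of a regular function defined over $K'$. Therefore
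\begin{equation}\label{gal}
\sigma\Psi_\nu(y,1)=\Psi_\nu(g_\sigma y,1)\qquad(\sigma\in\Gal(\Qb/K')),
\end{equation}
and each $S_t$ is left $\cG$-invariant.

Passing from the \'etale coordinates to the coordinates $X$ changes the leading Taylor form by a linear substitution. The entries of this substitution are values at $x_y$ of fixed regular functions on the chart. So \eqref{ht} gives
\begin{equation}\label{lead}
h(\Psi_\nu(y,1))\leq CTj^2\qquad\text{if }y\in g\cK a^j\text{ and }|\nu|=\ord(y)<T .
\end{equation}

\subsection*{Step 2: extrapolation}
Let $j_0\leq j\leq j_1$, $\tau=\lceil T/j^2\rceil$ and $\tau<t\leq T$. We claim that
\begin{equation}\label{move}
\mu_j(bg,S_{t-\tau})\geq\mu_j(g,S_t)-4\eps .
\end{equation}

By Proposition \ref{points}(4) and Cauchy's inequalities, all $\Psi_\nu(y,\cdot)$ with $|\nu|\leq T$ are bounded by $M_j=e^{CTj^2}$ on a fixed neighbourhood of $B_\infty$ in $G_\CC$. For $\beta\in\Gamma_B$ we have
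$$\Psi(y,\beta^{-1}u)=\mathbf p(\Phi_{\beta y}(u))\,(u^{-1}\beta\cdot\xi').$$
After increasing the constant in $M_j$, it follows from \eqref{almost} that
$$|\Psi_\nu(y,\beta^{-1}u)-\Psi_\nu(\beta y,u)|\leq M_j|\Theta|$$
for $u$ in a fixed neighbourhood of $1$.

Suppose $|\nu|<t-\tau$ and $\beta y\in S_t$. Then $\Psi_\nu(\beta y,\cdot)$ vanishes to order at least $\tau$ at $1$. Let $\rho_*$ be as in Lemma \ref{schwarz} with $m=\dim B_\infty$. On the $\rho_*$-ball about $\beta^{-1}$ we get
$$|\Psi_\nu(y,\cdot)|/M_j\leq(C\rho_*)^\tau+|\Theta|\leq\rho_*^{\,\tau/2},$$
by the choice of $j_0$ and $C_2$. Apply Lemma \ref{schwarz} on a connected neighbourhood of $B_\infty$ in $B_\CC$. Since $\tau\eps/\rho\geq Tj^6$, we obtain
\begin{equation}\label{small}
\log|\Psi_\nu(y,1)|\leq-cTj^6\qquad(y\in S_t^+,\ |\nu|<t-\tau).
\end{equation}

The group $\cG'=\cG\cap bg\cK(bg)^{-1}$ acts on $bg\cK a^j$ and preserves its measure. It is the image of $\Gal(\Qb/K'')$ for a field $K''\supset K'$ of degree at most $C$. Let $y\in bg\cK a^j$, and suppose that a proportion at least $\eps$ of its $\cG'$-orbit lies in $S_t^+$. If $\ord(y)<t-\tau$, choose $\nu$ with $|\nu|=\ord(y)$ and $\Psi_\nu(y,1)\neq0$. Then \eqref{liouville}, \eqref{gal}, \eqref{lead} and \eqref{small} give
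$$\eps\cdot cTj^6\leq CTj^2,$$
which is false when $j_0$ is large. So $y\in S_{t-\tau}$. The remaining orbits contribute at most $\eps$ to $\mu_j(bg,S_t^+)$. Now \eqref{move} follows from Proposition \ref{spread}(1).

Read each chosen word from right to left. A letter in $\cG$ does not change $\mu_j(\cdot,S_t)$, and for a letter in $B_\lambda$ we use \eqref{move}. By \eqref{step},
$$\mu_{j+1}(1,S_{t-R\tau})\geq\mu_j(1,S_t)-4Rj^{-2}\qquad(R\tau<t\leq T).$$
We have $\tau\leq2Tj^{-2}$, and $\sum_{j\geq j_0}j^{-2}$ is as small as we please. Starting from \eqref{start}, we conclude that
\begin{equation}\label{end}
\mu_{j_1}(1,S_{T/2})\geq1-\eps_0 .
\end{equation}

\subsection*{Step 3: too many zeros}
For $X\in\mathfrak g$ and a rational map $\mathbf q:Z\to\cV$, put $\nabla_X\mathbf q=X\mathbf q+X\cdot\mathbf q$. The first term is the derivative along the vector field, and the second is the action on $\cV$. Then
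\begin{equation}\label{nabla}
X\big(u\cdot\mathbf q(\Phi_y(u))\big)=u\cdot(\nabla_X\mathbf q)(\Phi_y(u)).
\end{equation}
Let $\mathcal W\subset\cV\otimes\CC(Z)$ be the span of all $\nabla_{X_1}\cdots\nabla_{X_i}\mathbf p$. The span of those with at most $i$ factors grows strictly with $i$ until it stabilizes, so $i<N$ suffices.

By \eqref{nabla}, the subspace $u\cdot\mathcal W(\Phi_1(u))$ of $\cV$ is constant outside a proper analytic subset of $\mathcal U$. By Proposition \ref{points}(1) it is invariant under $\Gamma\cap\cK$, which is Zariski dense in $G_\CC$. It is nonzero, so it is all of $\cV$. We can therefore choose $N$ of these derivatives of $\mathbf p$ whose determinant $\Delta$, in the basis $p_1,\dots,p_N$, is a nonzero regular function on $Z$. On our affine open set, $\Delta$ is a polynomial of degree at most $CN(T+N)\leq CNT$.

Let $y\in S_{T/2}$. Evaluating the $N$ chosen derivatives at $u^{-1}\cdot\xi'$ gives derivatives of $\Psi(y,u)$ of order less than $N$. These vanish at $1$ to order at least $T/2-N\geq T/4$. Some $p_i(\xi')$ is nonzero, so by Cramer's rule $\Delta$ vanishes to order at least $T/4$ at $x_y$. In particular $\varphi=\Delta\circ\Phi_1$ vanishes to that order at $\beta^{-1}$ for every $\beta\in\Gamma\cap S_{T/2}$.

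Normalize $\sup_{\cN_2}|\varphi|=1$, and fix a closed complex ball $\cN_0\subset\cN_2$. By \eqref{end}, Proposition \ref{spread}(2) and Lemma \ref{schwarz} (with $\tau=T/8$, $\rho=j_1^{-10}$ and a fixed $\eps$),
$$\sup_{\cN_0}\log|\varphi|\leq-cTj_1^{10}.$$
On the other hand, on an irreducible affine variety, the maximum of a polynomial of degree $D$ on a fixed compact set is at most $C^D$ times its maximum on a fixed ball. This is the Bernstein--Walsh inequality of Sadullaev \cite{Sad}. It gives
$$\sup_{\cN_0}\log|\varphi|\geq-CNT .$$
Hence $j_1^{10}\leq CN$, contrary to the choice of $j_1$. So $|\Theta|>e^{-C_2T}$, which proves Theorem \ref{main}. \qed

\section{Examples}\label{sec:ex}

\begin{example}\label{exRM}
Let $A$ and $F$ be as in Theorem \ref{thmB}. Let $\mathfrak s$ be the space of trace zero elements of $\End_F(H_1)\cong M_2(F)$, and let $\mathfrak s_0=\mathfrak s\cap(\End(A)\otimes\Q)$. It has dimension $1$ if $A$ has CM and $0$ otherwise. The orthogonal complement $V$ of $\mathfrak s_0$ in $\mathfrak s$ is a Clifford datum.
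\end{example}
\begin{proof}
There is a polarization $\operatorname{Tr}_{F/\Q}\langle\,,\rangle$ with $\langle\,,\rangle$ alternating and $F$-bilinear. Elements of $\mathfrak s$ are skew-adjoint and satisfy $v^2=-\det v$. At a real place this form has signature $(2,1)$, and the complex structure is the product of an orthonormal basis of its orthogonal complement. This gives (C1). Condition (C2) holds because $F$ and $\mathfrak s_0$ act algebraically on $H_1^{\dR}$.

For (C3), enlarge $K$ until the determinant of the $\lambda$-adic representation is the square of a character, and divide by that character. The resulting $g_\sigma$ has determinant $1$ and commutes with $\mathfrak s_0$, so it lies in $\Spin(V)$. By Faltings \cite{Fal}, every open subgroup acts semisimply with commutant $(F\oplus\mathfrak s_0)\otimes F_\lambda$.

Without CM, the image of an open subgroup is therefore Zariski dense in $\SL_2$, so it acts irreducibly on $V\otimes F_\lambda$. With CM, the image is infinite and contains an element acting on the plane $V\otimes F_\lambda$ as a rotation $g\neq\pm1$. Since $q(\gamma)\neq0$, the vectors $\gamma$ and $g\cdot\gamma$ are independent. As $g-1$ is invertible, $g\cdot\gamma-\gamma$ and $g^2\cdot\gamma-\gamma$ span the plane.
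\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\delta\in H_1$ be the given class, and let $\nu\in\mathfrak s$ be the map $x\mapsto\langle x,\delta\rangle\delta$. For $\xi\in\mathfrak s^{\dR}$ we have $(\xi,\nu)=\frac12\langle\xi\delta,\delta\rangle$. By the Legendre--Riemann relation, $2\pi i\langle\,,\rangle$ is a nonzero algebraic multiple of the determinant in the de Rham basis. Hence
$$(\xi,\nu)=Q_\xi(\omega,\eta)/\pi,$$
where $\xi\mapsto Q_\xi$ is a linear bijection from $\mathfrak s^{\dR}$ onto the binary quadratic forms over $\Qb$.

Write $\nu=\gamma+\nu_0$ and $\xi=\xi_V+\xi_1$ according to $\mathfrak s=V\oplus\mathfrak s_0$. Then $\gamma\neq0$ because $\nu$ is nilpotent, and $(\xi,\nu)=(\xi_V,\gamma)+(\xi_1,\nu_0)$. The last term is a linear form in $\xi_1$ with algebraic coefficients. For algebraic $\xi_0$, we bound $|(\xi,\nu)-\xi_0|$ by Theorem \ref{main} if $\xi_V\neq0$, and by Liouville's inequality if $\xi_V=0$. This proves (L), and shows that the relations correspond exactly to $\xi\in\mathfrak s_0\otimes_F\Qb$.
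\end{proof}

We note two facts about the relation in the CM case. If $0\neq\xi\in\mathfrak s_0$, then $\xi$ is a real multiple of the complex structure at each place. So $\langle\xi\delta,\delta\rangle\neq0$, and the relation involves $\pi$. Also $\xi$ preserves the Hodge filtration. So if $\omega$ comes from the holomorphic form, $Q_\xi$ has no term in $\eta^2$.

\begin{example}\label{exRam}
Write $s=k/N$ in lowest terms. For $x\neq\pm1$ consider the curve
$$v^2=y^{2N}+2xy^N+1$$
with automorphisms $\zeta(y,v)=(e^{2\pi i/N}y,v)$ and $\iota(y,v)=(1/y,v/y^N)$. Take the part of its Jacobian on which the eigenvalues of $\zeta$ are primitive $N$-th roots of unity, and let $A_x$ be its image under $1-\iota$. For algebraic $x$ it satisfies the hypothesis of Theorem \ref{thmB} with $F=\Q(\cos2\pi s)$. For $\Re x>0$ one may take
$$\omega=\pi f(x),\qquad\eta=\pi f'(x),\qquad\text{where }f(x)={}_2F_1\Big(s,1-s;1;\frac{1-x}2\Big).$$
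\end{example}
\begin{proof}
The forms $\omega_j=y^{j-1}dy/v$, $0<j<N$, are a basis of the holomorphic forms. They satisfy $\zeta^*\omega_j=e^{2\pi ij/N}\omega_j$ and $\iota^*\omega_j=-\omega_{N-j}$. So the holomorphic forms of $A_x$ are spanned by the $\omega_j+\omega_{N-j}$ with $(j,N)=1$, and $\dim A_x=[F:\Q]$. We let $2\cos2\pi s$ act as $\zeta+\zeta^{-1}$.

Let $\delta_0$ be the path from $(0,1)$ to infinity lying over the positive real axis. Its endpoints are fixed by $\zeta$, so $\delta=(2-\zeta-\zeta^{-1})\delta_0$ is a cycle. Expanding in powers of $1-x$ and using the beta integral, we find
$$\int_0^\infty\frac{t^{s-1}\,dt}{\sqrt{t^2+2xt+1}}=\frac{\pi f(x)}{\sin\pi s},\qquad\text{hence}\qquad
\int_\delta(\omega_k+\omega_{N-k})=\frac{8\sin\pi s}N\,\pi f(x).$$
The Gauss--Manin derivative of this form is an algebraic class in the same eigenspace, and it gives $\pi f'(x)$ in the same way. The differential equation of $f$ has irreducible monodromy, so the periods of the form span all its solutions. Its Wronskian does not vanish for $x\neq\pm1$. The two classes are therefore a basis of the eigenspace.
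\end{proof}

The abelian variety attached to $(s,z)$ is $A_x$ with $x=\sqrt{1-z}$, $\Re x>0$.

\begin{proof}[Proof of Theorem \ref{thmA}]
By Clausen's formula,
$$\sum_{n\geq0}\frac{(\frac12)_n(s)_n(1-s)_n}{n!^3}z^n=f(x)^2 .$$
Apply $z\frac d{dz}=\frac{x^2-1}{2x}\frac d{dx}$ once and twice, and eliminate $f''$ by the differential equation. The sums with factors $1,n,n^2$ are obtained from $f^2,ff',f'^2$ by an invertible triangular matrix over $\Qb$. So $\pi^2$ times the difference of the two sides of \eqref{shape} is the general linear form in $\omega^2,\omega\eta,\eta^2,\pi$. Its coefficient of $\eta^2$ is a nonzero multiple of $a_2$. Theorem \ref{thmB} and the two facts noted after its proof give both assertions.
\end{proof}

\begin{corollary}\label{cor36}
Let $s\in\{\frac12,\frac13,\frac14,\frac16\}$, and let $z\neq0$ be rational with $-1\leq z<1$. Every identity \eqref{shape} is a multiple of one of the $36$ series in \cite{CG}.
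\end{corollary}
\begin{proof}
Here $A_x$ is an elliptic curve. In the classical parametrization $z=1/J(\tau)$ of \cite[\S2]{CG}, the analytic continuations of $f$ span $(\Q+\Q\tau)f$. So $A_x$ has CM exactly when $\tau$ is imaginary quadratic. The rational values of $J$ at such points are listed in \cite[\S3]{CG}, and $36$ of them fall in our range. By Theorem \ref{thmA}, each carries one identity and no other $z$ carries any.
\end{proof}

\begin{corollary}\label{corfin}
If the denominator of $s$ is not $2,3,4$ or $6$, then only finitely many $z$ carry a nonzero identity \eqref{shape}.
\end{corollary}
\begin{proof}
Now $[F:\Q]>1$. The eigenspaces of $F$ are the local systems of the equations of $f$ with parameters $s'=k'/N$, where $(k',N)=1$ and $0<k'<N/2$. The monodromies $u_\pm$ about $x=\pm1$ are unipotent, and $u_+u_-$ has trace $2\cos2\pi s'$. Hence $u_+^mu_-^m$ has trace $2-4m^2\sin^2\pi s'$.

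Each eigenspace thus has Zariski dense monodromy in $\SL_2$, and no two have the same traces up to sign on a subgroup of finite index. By Goursat's lemma the algebraic monodromy group is $\SL_2^{[F:\Q]}$, and all its real factors are non-compact. For a special curve only one factor is non-compact. So $x\mapsto A_x$ traces a curve that is not special. By the Andr\'e--Oort theorem \cite{Tsi}, such a curve contains only finitely many CM points.
\end{proof}

\begin{example}\label{exK3}
Let $X/\Qb$ be a K3 surface and $F=\Q$. Let $V$ be the transcendental part of $H^2(X,\Q(1))$, with the intersection form of signature $(2,w-2)$. Let $A$ be the Kuga--Satake variety whose homology is the Clifford algebra of $V$. Then $V$, acting by left multiplication, is a Clifford datum.
\end{example}
\begin{proof}
Condition (C1) is the Kuga--Satake construction \cite{DelK3}. The polarization is $\pm\operatorname{tr}(v_1v_2\bar xy)$, where $v_1,v_2$ are orthogonal positive rational vectors and the bar is the anti-involution equal to $-1$ on $V$.

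The variety $A$ is defined over a number field, and the embedding $V\subset\End(H_1)$ is absolute Hodge \cite{DelK3,AndreK3}. This gives (C2), with $V^{\dR}$ the de Rham structure coming from $X$. It also shows that an open subgroup of the Galois group acts through $\mathrm{GSpin}(V)$, which gives $g_\sigma$.

By the Mumford--Tate conjecture for K3 surfaces, proved by Tankeev and by Andr\'e \cite{AndreK3}, the Galois image on $V\otimes\Q_\ell$ has Lie algebra $\mathfrak h\otimes\Q_\ell$, where $\mathfrak h$ is the Lie algebra of the Hodge group. The span of the $g_\sigma\cdot\gamma-\gamma$ is Galois stable and contains $\mathfrak h\gamma\neq0$. It therefore contains a nonzero rational Hodge substructure. Since $V$ is irreducible, the span is everything.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The algebraic parts of $\gamma$ and of the $\xi_i$ contribute algebraic multiples of $2\pi i$. On the transcendental parts, $(2\pi i)^{-1}\int_\gamma\xi$ is the pairing $(\xi,\gamma)$ of Example \ref{exK3}. Apply Theorem \ref{main} if both transcendental parts are nonzero, and Liouville's inequality otherwise.
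\end{proof}

\appendix

\section{Proof of Lemma \ref{jets}}\label{appJ}
We work in one chart. Its coordinate ring is $\mathcal R\otimes\Q$, where $\mathcal R=\Z[1/n_0][z_1,\dots,z_e]$. Let $\mathcal R_D$ be the span of the monomials of degree at most $D$ in the $z_i$. After enlarging $n_0$, we may assume that the coordinates $t$ are \'etale over $\Z[1/n_0]$, and that the $f_i$, the polarized abelian scheme and its frame are defined over $\mathcal R$.

We may also assume that the finitely generated algebra $\bigoplus\mathcal R_D/\mathcal R_{D-1}$ has no torsion. Then $\mathcal R\cap\Q\mathcal R_D=\mathcal R_D$. As $u$ is symplectic, the entries of $u^{-1}$ are those of $u$ up to sign.

Put $\partial^{[\nu]}=\partial_t^\nu/\nu!$. These operators preserve $\mathcal R$, by \'etaleness, and each $\partial_{t_i}$ raises degrees by a bounded amount. Hence
$$\partial^{[\nu]}f_i\in\mathcal R_{C(|\nu|+1)},\qquad\partial^{[\nu]}u=u\,G_\nu,$$
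where $G_\nu$ has entries in $\Q\mathcal R_{C|\nu|}$. Put $d_m=\operatorname{lcm}(1,\dots,m)$ and $d_0=1$. We claim that $d_{|\nu|}G_\nu$ has entries in $\mathcal R$.

Let $p\nmid n_0$, and take a point of the chart over the Witt vectors of a finite field. Centre the coordinates there, and lift Frobenius by $t_i\mapsto t_i^p$. The Gauss--Manin connection of an abelian scheme carries a horizontal Frobenius, whose matrix $\phi(t)$ is such that $\phi$ and $p\phi^{-1}$ are integral. The matrix $Y=u^{-1}$ of horizontal sections, with $Y(0)=1$, satisfies
$$Y(t)=\phi(t)\,Y^{\mathrm{Frob}}(t^p)\,\phi(0)^{-1}.$$
Its coefficients of order less than $p$ are integral, since $\nu!$ is then a unit. By induction, its coefficients of order less than $p^{i+1}$ have valuation at least $-i$. So $d_{|\nu|}G_\nu$ is integral at every such point. Since $\mathcal R$ is smooth, the claim follows.

Now take a product of at most $2k$ Taylor coefficients of entries of $u$, of total order at most $T$. The $i$-th largest order is at most $T/i$. So, as in \cite[Chapter I]{AndreG}, the integer
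$$D_T=\prod_{i\leq2k}d_{\lfloor T/i\rfloor}\leq e^{CT\log k}$$
is a common denominator for all such products. For a place $v$ put $\|x_y\|_v=\max(1,|z_1(x_y)|_v,\dots,|z_e(x_y)|_v)$. At finite places not dividing $n_0$, every coefficient in the lemma is bounded by $|D_T|_v^{-1}\|x_y\|_v^{CT}$.

At the other places we use the fact that $(z,u)$ satisfies a fixed polynomial system of differential equations. By the method of majorants, the solution converges and is bounded by $C\|x_y\|_v$ on a polydisc of radius $(C\|x_y\|_v)^{-C}$. Cauchy's inequalities then bound every coefficient by $(C\|x_y\|_v)^{CT}$. Summing logarithms over all places proves the lemma. \qed

\section{Proof of Lemma \ref{schwarz}}\label{appS}
The facts on plurisubharmonic functions used here are in \cite[Chapters I and III]{Dem}. Let $\psi=\log|\varphi|$ and $E=-\sup_{\cN_0}\psi$. We may assume $0<E\leq\tau/\rho$. The non-positive plurisubharmonic functions on $\cN$ with supremum $-1$ on $\cN_0$ form a relatively compact subset of $L^1_{\mathrm{loc}}$. So the $L^1$-norm of $\psi$ on any fixed compact set is at most $CE$.

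Cover $\mathcal M_0$ by finitely many holomorphic charts in which $\mathcal M$ is $\R^m\subset\CC^m$. A fixed compact part of one of them contains at least $c\eps\rho^{-m}$ points of $S$ at mutual distance at least $2\rho$. Let $p$ be one of these, and let $I(t)$ be the mean of $\psi$ on the sphere of radius $t$ about $p$. The mean over a sphere is at least the mean over the ball, so
$$I(\rho)\geq-CE\rho^{-2m}\geq-C\tau\rho^{-2m-1}.$$
By hypothesis $I(c\rho_*)\leq-\tau\rho^{-2m-2}$.

The function $I$ is convex in $\log t$, and its slope is a constant times $t^{2-2m}$ times the mass of $\Delta\psi$ in the ball of radius $t$. For small $\rho$, the two estimates show that the slope at $t=\rho$ is at least $\tau/2$. So the $\rho$-ball about $p$ carries mass at least $c\tau\rho^{2m-2}$. These balls are disjoint and lie in the tube $|\Im z|\leq\rho$. Their union $\Omega$ therefore satisfies
$$\int_\Omega\Delta\psi\geq c\tau\eps\rho^{m-2}.$$

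The function $\psi_\rho=(\rho^2+|\Im z|^2)^{1/2}$ is plurisubharmonic and uniformly bounded on the chart. On the tube, $dd^c\psi_\rho$ is at least $c/\rho$ times the standard K\"ahler form. The Chern--Levine--Nirenberg inequality gives
$$\rho^{1-m}\int_\Omega\Delta\psi\leq C\int_\Omega dd^c\psi\wedge(dd^c\psi_\rho)^{m-1}\leq CE .$$
Hence $E\geq c\tau\eps/\rho$. \qed

\end{document}
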